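\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\Sub}{\mathcal S}
\newcommand{\Tr}{\mathsf T}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\LO}{\mathrm{LO}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\PCA}{\boldsymbol\Sigma^1_2}
\newcommand{\restr}{\mathbin{\upharpoonright}}
\title[Borel conjugacy of subshifts and diffeomorphisms]{Borel conjugacy of subshifts and surface diffeomorphisms is universal $\boldsymbol\Sigma^1_2$}
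\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom
\begin{abstract}
We prove that Borel conjugacy of binary subshifts is a universal $\PCA$ equivalence relation. So is Borel conjugacy of smooth diffeomorphisms of any closed manifold of dimension at least two. Universality already holds among systems of entropy zero that have the same ergodic measures, counted up to isomorphism and with multiplicity. We also show that Borel reducibility of countable Borel equivalence relations is a universal $\PCA$ quasi-order, and that their bireducibility and isomorphism are universal $\PCA$ equivalence relations. This determines the exact complexity of classification problems studied by Adams and Kechris, Gao, and Clemens. The proof resembles the weighted-block method of Dai, Deng, Shi, Wu, and Yang, with countable ordinals in place of integers. Each weight is represented by a jump hierarchy, repeated over every oracle, and a Borel map is tested at an oracle that codes it. Toeplitz sequences and nested twists then realize the resulting families of odometers on compact spaces.
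\end{abstract}
\maketitle

\section{Introduction}

A \emph{Borel system} is a standard Borel space together with a Borel bijection of that space. Two Borel systems are \emph{Borel conjugate} if some Borel bijection intertwines them. Every homeomorphism of a compact metric space defines a Borel system. A Borel conjugacy may ignore the topology, but it must transport all invariant measures at once. We determine the complexity of this relation for subshifts and for smooth diffeomorphisms.

Let $\N=\{0,1,2,\ldots\}$. Let $\Sub$ be the compact space of nonempty closed shift-invariant subsets of $2^\Z$, with the Vietoris topology. For a closed smooth manifold $M$, let $\Diff(M)$ be the Polish group of its $C^\infty$ diffeomorphisms. A \emph{Borel embedding} of one system into another is an equivariant Borel injection. Its image is an invariant Borel set, so the Schr\"oder--Bernstein argument shows that two systems embedding into each other are Borel conjugate. An invariant Borel set is \emph{full} if it has measure one for every nonatomic ergodic invariant probability measure. An \emph{almost Borel embedding} is a Borel embedding defined on a full set, and an \emph{almost Borel conjugacy} is a Borel conjugacy between full sets; see \cite{Hochman,BB}.

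For binary relations $R$ and $R'$ on standard Borel spaces $X$ and $X'$, write $R\leq_BR'$ if some Borel map $f:X\to X'$ satisfies
\begin{equation}\label{eq:reduction}
 x\mathrel Ry\quad\Longleftrightarrow\quad f(x)\mathrel{R'}f(y)
 \qquad(x,y\in X).
\end{equation}
A set is $\PCA$ if it is the projection of a coanalytic set. A $\PCA$ equivalence relation is \emph{universal} if every $\PCA$ equivalence relation reduces to it in the sense of \eqref{eq:reduction}. Universal $\PCA$ quasi-orders are defined in the same way. The upper bounds that we need are routine.

\begin{proposition}\label{prop:upper}
Borel conjugacy, almost Borel conjugacy, and Borel embeddability are $\PCA$ relations on $\Sub$ and on $\Diff(M)$.
\end{proposition}
\begin{proof}
The Borel subsets of a Polish space have a coanalytic set of codes on which membership is both analytic and coanalytic \cite[Theorem~35.5]{Kechris}. After fixing a Borel isomorphism of the phase space with $2^\N$, we code a Borel self-map by a sequence of such codes. The statements that coded maps are equivariant, injective, or mutually inverse between coded sets use only universal quantifiers over points, and so are coanalytic. Fullness quantifies universally over a Borel set of measures, and having a null analytic section is a coanalytic condition \cite[Theorem~29.26]{Kechris}. It remains to quantify existentially over the codes.
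\end{proof}

\begin{theorem}\label{thm:main}
Let $\mathcal X$ be $\Sub$, or $\Diff(M)$ for a closed manifold $M$ of dimension at least two. Borel conjugacy and almost Borel conjugacy on $\mathcal X$ are universal $\PCA$ equivalence relations. Borel embeddability on $\mathcal X$ is a universal $\PCA$ quasi-order.
\end{theorem}

None of this complexity has to come from the individual invariant measures. Say that two systems have the \emph{same ergodic data} if there is a bijection between their sets of ergodic invariant probability measures under which corresponding measure-preserving systems are isomorphic.

\begin{theorem}\label{thm:fixed-data}
Let $\mathcal X$ be as above, and let $\preceq$ be a $\PCA$ quasi-order on a standard Borel space. There is a Borel map $x\mapsto\mathbf X_x\in\mathcal X$ with the following properties.
\begin{enumerate}
\item If $x\preceq y$, there is a Borel embedding of $\mathbf X_x$ into $\mathbf X_y$. Otherwise there is not even an almost Borel embedding.
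\item All the systems $\mathbf X_x$ have the same ergodic data. Each of their ergodic measures has discrete spectrum, and their topological entropy is zero.
\end{enumerate}
In the smooth case, the diffeomorphisms can be chosen to preserve any given smooth volume.
\end{theorem}

The same encoding determines the complexity of Borel reducibility itself. An equivalence relation is \emph{countable} if its classes are countable. A family $(E_x)$ of equivalence relations on subsets of a fixed standard Borel space is a \emph{Borel family} if $\{(x,\xi,\eta):\xi\mathrel{E_x}\eta\}$ is Borel.

\begin{theorem}\label{thm:cber}
For every $\PCA$ quasi-order $\preceq$ on a standard Borel space, there is a Borel family $(E_x)$ of countable Borel equivalence relations such that
\begin{equation}\label{eq:cber}
 x\preceq y\quad\Longleftrightarrow\quad E_x\leq_BE_y.
\end{equation}
If $x\preceq y$ and $y\preceq x$, then $E_x$ and $E_y$ are Borel isomorphic.
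\end{theorem}

Reducibility, bireducibility, and isomorphism of countable Borel equivalence relations are $\PCA$ in the usual codes \cite{AK}. By Theorem~\ref{thm:cber}, all three are universal.

Earlier work on these problems concerns two different measures of complexity. A relation can be studied as a set of pairs, or it can be placed in the order $\leq_B$. Adams and Kechris embedded inclusion of Borel sets into reducibility of countable Borel equivalence relations, and proved that reducibility and bireducibility are complete $\PCA$ sets of pairs \cite{AK}. Gao used their technique to reduce every analytic equivalence relation to bireducibility, and obtained analogous results for Borel automorphisms \cite{Gao}. Clemens raised both complexity questions for conjugacy of arbitrary Borel automorphisms. He proved that it is a complete $\PCA$ set and gave lower bounds in the order $\leq_B$ \cite{Clemens}. Completeness as a set allows the two objects being compared to be built together, whereas \eqref{eq:reduction} requires each to be built from its own input. To our knowledge, the exact position of these relations under $\leq_B$ has remained open. Theorems~\ref{thm:main} and~\ref{thm:cber} determine it. The first also replaces arbitrary Borel automorphisms by expansive or smooth systems on compact spaces.

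Several neighboring classification problems are much simpler. Topological conjugacy of subshifts is a universal countable Borel equivalence relation \cite{ClemensShift}. Isomorphism of ergodic transformations is analytic, although it is not Borel \cite{FRW}, even for smooth diffeomorphisms of the torus \cite{FW}. There are also positive results for Borel conjugacy itself. Hochman showed that entropy classifies mixing shifts of finite type up to almost Borel conjugacy \cite{Hochman}. Boyle and Buzzi found complete numerical invariants for Borel conjugacy of $C^{1+}$ surface diffeomorphisms when measures of entropy zero are disregarded \cite{BB}. Theorem~\ref{thm:fixed-data} shows that the disregarded part can have the largest possible complexity, already for area-preserving $C^\infty$ maps.

Our method resembles the proof by Dai, Deng, Shi, Wu, and Yang that topological isomorphism of procountable groups is universal analytic \cite{DDSWY}. They express a universal analytic relation through bounded changes of integer weights. Extending a construction of Gao, Nies, and Paolini, they represent each weight by a block and repeat that block at every depth of a tree. A uniform homeomorphism is tested at a single depth, chosen from its modulus of continuity, and this test bounds the weights \cite[Section~3]{DDSWY}. A rigid functor carries the conclusion to groups.

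We work one level higher in the projective hierarchy. Our weights are ordinals, depths correspond to oracles, and the modulus of continuity corresponds to a real that codes a Borel map. The block of weight $\alpha$ is the hierarchy of the first $\alpha$ Turing jumps of the oracle. Section~\ref{sec:weights} introduces these objects, and Section~\ref{sec:reconstruction} proves the reconstruction theorem. No theorem of \cite{DDSWY} is needed: the counterpart of their counting estimate is a classical property of ill-founded jump hierarchies \cite{Harrison,EP}. Accumulating witnesses to make a reduction respect transitivity is in the spirit of Louveau and Rosendal \cite{LR}.

Section~\ref{sec:dynamics} passes to dynamics by placing a rigid ergodic system over each point of a fibered set. This device, and its connection with Borel uniformization, are due to Adams and Kechris \cite{AK}. Section~\ref{sec:realization} realizes the resulting systems on compact spaces. Compactness and smoothness create periodic orbits and invariant circles, which are themselves visible to Borel conjugacy. We add a substitute for each one that is missing, so that these auxiliary orbits do not depend on the input.

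\section{Ordinal weights and their blocks}\label{sec:weights}

\subsection{A bounded-weight presentation}
Put $\C=2^\N$, identified with the power set of $\N$. Fix a $\PCA$ quasi-order $\preceq$ for the rest of the paper. Its domain may be taken to be a Borel subset of $\C$. Extending the relation by equality, we assume that the domain is $\C$.

Let $\LO$ be the Polish space of linear orders of $\N$, and let $\WO$ be the set of well-orders. Since $\WO$ is complete coanalytic \cite[Theorem~27.12]{Kechris}, there is a Borel map $L:\C^3\to\LO$ such that
\begin{equation}\label{eq:normal-form}
 x\preceq y\quad\Longleftrightarrow\quad
 \exists w\in\C\quad L(x,y,w)\in\WO.
\end{equation}
Regard $e=(u,v,w)\in\C^3$ as a directed edge from $u$ to $v$. Its \emph{weight} $\wt(e)$ is the order type of $L(e)$ if this is a well-order, and is $\infty$ otherwise. Paths are finite and directed. The weight of a path is the ordinal sum of the weights of its edges, and is $\infty$ if one of them is $\infty$. Each vertex has an empty path, of weight zero.

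\begin{proposition}\label{prop:weights}
For $x,y\in\C$, the following are equivalent.
\begin{enumerate}
\item $x\preceq y$.
\item There are $\alpha<\omega_1$ and a map $\pi$ from the paths ending at $x$ to the paths ending at $y$ that preserves initial vertices and satisfies $\wt(\pi\gamma)\leq\wt(\gamma)+\alpha$ for all $\gamma$.
\item Some path from $x$ to $y$ has weight less than $\omega_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Given (1), let $\pi$ append an edge supplied by \eqref{eq:normal-form}, and let $\alpha$ be its weight. Given (2), apply $\pi$ to the empty path at $x$. Given (3), apply \eqref{eq:normal-form} to each edge and use reflexivity and transitivity.
\end{proof}

The paths of countable weight form only a coanalytic set, which cannot serve as the phase space of a Borel system. We therefore allow all paths and record their weights by blocks.

\subsection{A block for every oracle}
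We write $\leq_T$ for Turing reducibility, $\oplus$ for the join, and $Y'$ for the Turing jump of $Y$. For $L\in\LO$, $H\subseteq\N\times\N$, and $a\in\N$, put
\[
 H_a=\{m:(a,m)\in H\},\qquad H_{<a}=\{(b,m)\in H:b<_La\}.
\]
For $t\in\C$, the set $H$ is a \emph{$t$-hierarchy on $L$} if
\begin{equation}\label{eq:hierarchy}
 H_a=(t\oplus H_{<a})'
\end{equation}
for every $a\in\N$. The \emph{block} $\mathcal H(L,t)$ is the set of these hierarchies. Membership is arithmetical in $(L,t,H)$, and in particular Borel.

We use three standard facts from effective descriptive set theory \cite{Moschovakis,Sacks}.
\begin{itemize}
\item[(E1)] A Borel map between recursively presented Polish spaces has a $\Delta^1_1(t)$ graph for some $t\in\C$. The element of a $\Sigma^1_1(t)$ singleton is $\Delta^1_1(t)$.
\item[(E2)] The $\Delta^1_1(t)$ subsets of $\N$ are closed under the jump. By Kleene's theorem, each is recursive in the $t$-hierarchy on some $t$-recursive well-order of $\N$.
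\item[(E3)] The set $\{(t,Y)\in\C^2:Y\text{ is }\Delta^1_1(t)\}$ is coanalytic.
\end{itemize}

Part (2) of the next lemma is classical \cite{Harrison,EP}. We give its proof, since we apply it without any assumption on the complexity of $L$.

\begin{lemma}\label{lem:blocks}
Let $L\in\LO$.
\begin{enumerate}
\item If $L\in\WO$, then $\mathcal H(L,t)$ has exactly one element $H(L,t)$ for each $t$, and $t\mapsto H(L,t)$ is Borel.
\item If, for some $t$, the block $\mathcal H(L,t)$ has a $\Delta^1_1(t)$ element, then $L\in\WO$.
\end{enumerate}
\end{lemma}
\begin{proof}
Existence and uniqueness in (1) follow by transfinite recursion. The map has a Borel graph and is therefore Borel \cite[Theorem~14.12]{Kechris}.

For (2), let $H\in\mathcal H(L,t)$ and suppose that $a_0>_La_1>_L\cdots$. Put $Y_n=H_{a_n}$. By \eqref{eq:hierarchy},
\begin{equation}\label{eq:descending}
 t\leq_TY_n,\qquad Y_{n+1}'\leq_TY_n\qquad(n\in\N).
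\end{equation}
Let $\mathcal I$ consist of the sets recursive in every $Y_n$. It contains $t$ and is closed under joins, jumps, and Turing reducibility.

Let $G$ be the $t$-hierarchy on a $t$-recursive well-order $W$. For an initial segment $I$ of $W$, put $G^I=G\cap(I\times\N)$. We show that $G^I\in\mathcal I$ by induction on the order type of $I$. If $I$ has a largest element $a$, then $G^I\leq_T(t\oplus G^{I\setminus\{a\}})'$, and the induction hypothesis applies. Suppose that $I$ has no largest element, and fix $n$. By the induction hypothesis and uniqueness of the recursion, $(b,m)\in G^I$ exactly when $b\in I$ and $(b,m)$ belongs to some $Y_n$-recursive set that satisfies \eqref{eq:hierarchy}, for the order $W$, at every $a\leq_Wb$. Since $t$, $W$, and $I$ are recursive in $Y_n$, this definition is $\Sigma^0_k$ in $Y_n$, with $k$ independent of $n$. Thus \eqref{eq:descending} gives
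\[
 G^I\leq_TY_{n+k}^{(k)}\leq_TY_n\qquad(n\in\N),
\]
which completes the induction.

By (E2), every $\Delta^1_1(t)$ set belongs to $\mathcal I$. If $H$ were $\Delta^1_1(t)$, we would obtain $H'\leq_TY_0\leq_TH$, which is impossible.
\end{proof}

\section{Recovering weights from Borel maps}\label{sec:reconstruction}

\subsection{The fibered sets}
Our base space is $Z=\C\times\C$. A point $(u,t)\in Z$ specifies an initial vertex and an oracle. A \emph{fibered set} is a Borel subset of $Z\times Y$ for some Polish space $Y$. A map between fibered sets is \emph{over $Z$} if it preserves the first coordinate.

Let $\Pi$ be the Polish space of finite sequences $((e_1,H^1),\ldots,(e_n,H^n))$, where $n\geq0$, $e_i\in\C^3$, and $H^i\subseteq\N\times\N$. Such a sequence is a \emph{$t$-certified path from $u$ to $x$} if $e_1,\ldots,e_n$ is a path from $u$ to $x$ and
\begin{equation}\label{eq:certified}
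 H^i\in\mathcal H(L(e_i),t)\qquad(1\leq i\leq n).
\end{equation}
For $n=0$ this means that $u=x$.

We also add points whose only purpose is to give all fibers the same size. By (E3), there is a closed set $N\subseteq\C\times\C\times\N^\N$ whose projection to $\C^2$ is $\{(t,Y):Y\text{ is not }\Delta^1_1(t)\}$. Each section $N_t\subseteq\C\times\N^\N$ has cardinality continuum and has no $\Delta^1_1(t)$ element. For $x\in\C$, define a subset of $Z\times(\Pi\sqcup(\C\times\N^\N))$ by
\begin{equation}\label{eq:fibered}
 A_x=\{(u,t,\gamma):\gamma\text{ is a $t$-certified path from $u$ to $x$, or }\gamma\in N_t\}.
\end{equation}
The set $A=\{(x,a):a\in A_x\}$ is Borel.

\begin{theorem}\label{thm:reconstruction}
For $x,y\in\C$, the following are equivalent.
\begin{enumerate}
\item $x\preceq y$.
\item There is a Borel injection $A_x\to A_y$ over $Z$.
\item There is a Borel map $A_x\to A_y$ over $Z$.
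\end{enumerate}
\end{theorem}

\subsection{The reconstruction argument and its converse}
\begin{proof}[Proof of Theorem~\ref{thm:reconstruction}]
Assume (3), and let $\varphi$ be such a map. The empty path gives a point $(x,t,\varnothing)\in A_x$ for every oracle $t$. Hence there is a Borel map $g$ on $\C$ with
\[
 \varphi(x,t,\varnothing)=(x,t,g(t))\qquad(t\in\C).
\]
By (E1), choose $t_0$ such that the graph of $g$ is $\Delta^1_1(t_0)$. The point $g(t_0)$ is then $\Delta^1_1(t_0)$, so it does not belong to $N_{t_0}$. It is therefore a $t_0$-certified path from $x$ to $y$, and each of its hierarchies is $\Delta^1_1(t_0)$. By Lemma~\ref{lem:blocks}(2), each of its edges has countable weight. Proposition~\ref{prop:weights} gives (1).

Conversely, assume (1), and choose an edge $e$ from $x$ to $y$ with $L(e)\in\WO$. On certified paths, put
\begin{equation}\label{eq:append}
 \varphi(u,t,\gamma)=\bigl(u,t,\gamma^\frown(e,H(L(e),t))\bigr),
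\end{equation}
and let $\varphi$ fix the points with $\gamma\in N_t$. This is an injection of $A_x$ into $A_y$ over $Z$, and it is Borel by Lemma~\ref{lem:blocks}(1). Thus (2) holds. The implication from (2) to (3) is trivial.
\end{proof}

The argument evaluates $\varphi$ at one point. That point depends on $\varphi$, which is why the blocks must be repeated over all oracles.

\begin{remark}\label{rem:same-fibers}
Every fiber of every $A_x$ is an uncountable Borel set. Thus $A_x$ and $A_y$ are Borel isomorphic fiber by fiber for all $x$ and $y$. The theorem detects whether the fiber maps can be assembled into a single Borel map.
\end{remark}

\subsection{A presentation by trees}
Identify $Z$ with $2^\N$ by interleaving coordinates. Let $\Tr=(2\times\N)^{<\N}$. A \emph{subtree} of $\Tr$ is a nonempty subset closed under initial segments. The subtrees form a compact subspace of $2^\Tr$. For a subtree $T$, its set of infinite branches $[T]\subseteq Z\times\N^\N$ is a fibered set. We write a branch as $b=(z,c)$.

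\begin{corollary}\label{cor:trees}
There is a continuous map $x\mapsto T_x$ from $\C$ to the subtrees of $\Tr$ with the following properties.
\begin{enumerate}
\item Each fiber of $[T_x]$ over $Z$ has cardinality continuum.
\item If $x\preceq y$, there is a Borel injection $[T_x]\to[T_y]$ over $Z$.
\item If there is a Borel map $[T_x]\to[T_y]$ over $Z$, then $x\preceq y$.
\end{enumerate}
\end{corollary}
\begin{proof}
There are a closed set $Q\subseteq\N^\N$ and a continuous bijection $\psi:Q\to A$ \cite[Theorem~13.7]{Kechris}. Let $\psi_0(c)\in\C$ and $\psi_1(c)\in Z$ be the parameter and the base point of $\psi(c)$. Put
\[
 T_x=\{(\psi_1(c)\restr n,\,c\restr n):n\in\N,\ c\in Q,\ \psi_0(c)\restr n=x\restr n\}.
\]
Whether a node of length $n$ belongs to $T_x$ depends only on $x\restr n$. Since $Q$ is closed and $\psi$ is continuous,
\[
 [T_x]=\{(\psi_1(c),c):c\in Q,\ \psi_0(c)=x\}.
\]
Thus $\psi$ induces a Borel isomorphism of $[T_x]$ with $A_x$ over $Z$. Apply Theorem~\ref{thm:reconstruction} and Remark~\ref{rem:same-fibers}.
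\end{proof}

\section{From fibered sets to dynamics}\label{sec:dynamics}

We replace each branch $(z,c)$ by an ergodic system that depends only on $z$ and determines $z$. Ergodicity makes a map between the resulting spaces induce a map between branches. Rigidity makes the induced map preserve the base.

\subsection{Odometers}
Let $q_0,q_1,\ldots$ be the odd primes, let $\Z_2$ be the group of $2$-adic integers, and put $K=\Z_2\times\prod_n\Z/q_n\Z$. For $z\in Z=2^\N$, let $1_z=(1,z(0),z(1),\ldots)\in K$. The closed subgroup generated by $1_z$ is
\[
 O_z=\Z_2\times\prod_{z(n)=1}\Z/q_n\Z.
\]
Translation by $1_z$ on $O_z$ is uniquely ergodic. Its invariant measure is the Haar measure $\mu_z$, which is nonatomic and depends continuously on $z$. Its eigenvalues are roots of unity, and $\exp(2\pi i/q_n)$ is an eigenvalue exactly when $z(n)=1$. Hence these measure-preserving systems are pairwise nonisomorphic.

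For a subtree $T$, define a Borel system by
\begin{equation}\label{eq:odometer-system}
 O(T)=\{(z,c,g):(z,c)\in[T],\ g\in O_z\},\qquad
 (z,c,g)\longmapsto(z,c,g+1_z).
\end{equation}
Call a Borel system \emph{inert} if no invariant probability measure makes it isomorphic to one of the systems $(O_z,\mu_z)$.

\begin{theorem}\label{thm:odometers}
Let $J$ be an inert Borel system. If $x\preceq y$, then $J\sqcup O(T_x)$ has a Borel embedding into $J\sqcup O(T_y)$. If it has an almost Borel embedding into $J\sqcup O(T_y)$, then $x\preceq y$.
\end{theorem}
\begin{proof}
For the first assertion, take the injection $\varphi$ from Corollary~\ref{cor:trees}(2). Use $(b,g)\mapsto(\varphi(b),g)$ on $O(T_x)$ and the identity on $J$.

Let $\Phi$ be an almost Borel embedding. For $b=(z,c)\in[T_x]$, the measure $\mu_b=\delta_b\times\mu_z$ is ergodic and nonatomic, so it is carried by the domain of $\Phi$. Its image $\Phi_*\mu_b$ is ergodic and defines a system isomorphic to $(O_z,\mu_z)$. Since $J$ is inert, this image is carried by $O(T_y)$. The branch coordinate is an invariant Borel function, so it has an almost sure value $b'=(z',c')$. Unique ergodicity gives $\Phi_*\mu_b=\mu_{b'}$, and comparison of eigenvalues gives $z'=z$.

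The graph of $b\mapsto b'$ is
\begin{equation}\label{eq:borel-graph}
 \bigl\{(b,b'):\mu_b\bigl(\Phi^{-1}(\{b'\}\times K)\bigr)=1\bigr\}.
\end{equation}
It is Borel because measures of Borel sections are Borel functions of the parameters \cite[Theorem~17.25]{Kechris}. Thus $b\mapsto b'$ is a Borel map over $Z$, and Corollary~\ref{cor:trees}(3) applies.
\end{proof}

\subsection{Bernoulli shifts}
For Theorem~\ref{thm:cber} we need fibers that can be distinguished by their orbit relations alone. We follow Thomas's approach to the Adams--Kechris theorem \cite{Thomas}, which rests on this case of Popa's cocycle superrigidity theorem \cite{Popa}.

\begin{theorem}\label{thm:popa}
Let $\Gamma$ be a countable group with an infinite normal subgroup having Kazhdan's property \textup{(T)}. Every measurable cocycle of a Bernoulli shift of $\Gamma$ with values in a countable group is cohomologous to a group homomorphism.
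\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cber}]
Choose distinct primes $r_\sigma$ for $\sigma\in2^{<\N}$, and let $V_\sigma$ be the direct sum of countably infinitely many copies of $\Z/r_\sigma\Z$. Put
\[
 \Gamma=\SL_3(\Z)\times\bigoplus_\sigma V_\sigma,\qquad
 \Gamma_z=\SL_3(\Z)\times\bigoplus_nV_{z\restr n}\leq\Gamma
 \quad(z\in Z).
\]
Let $Y$ be the free part of the shift action of $\Gamma$ on $2^\Gamma$. It is conull for the uniform product measure $\nu$. The restriction of the action to $\Gamma_z$ is a Bernoulli shift of $\Gamma_z$. Since $\SL_3(\Z)$ has property (T), Theorem~\ref{thm:popa} applies to it. Define $E_x$ on $[T_x]\times Y$ by
\[
 (z,c,\eta)\mathrel{E_x}(z',c',\eta')
 \quad\Longleftrightarrow\quad
 (z,c)=(z',c')\text{ and }\eta'\in\Gamma_z\eta.
\]
This is a Borel family of countable Borel equivalence relations. If $x\preceq y$, the injection in Corollary~\ref{cor:trees}(2) identifies $E_x$ with the restriction of $E_y$ to an invariant Borel set. If also $y\preceq x$, the Schr\"oder--Bernstein argument gives a Borel bijection $[T_x]\to[T_y]$ over $Z$, and hence an isomorphism.

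Now let $f$ be a Borel reduction of $E_x$ to $E_y$, and fix $b=(z,c)\in[T_x]$. By ergodicity of $\Gamma_z$, there is $b'=(z',c')$ such that $f(b,\eta)=(b',f_b(\eta))$ for almost every $\eta$. As in \eqref{eq:borel-graph}, the map $b\mapsto b'$ is Borel. By Corollary~\ref{cor:trees}(3), it suffices to show that $z'=z$.

Freeness defines a cocycle $\kappa$ with values in $\Gamma_{z'}$ by $f_b(\gamma\eta)=\kappa(\gamma,\eta)f_b(\eta)$. Theorem~\ref{thm:popa} gives a measurable map $\beta:Y\to\Gamma_{z'}$ and a homomorphism $\pi:\Gamma_z\to\Gamma_{z'}$ such that $\widetilde f(\eta)=\beta(\eta)f_b(\eta)$ satisfies
\begin{equation}\label{eq:untwisted}
 \widetilde f(\gamma\eta)=\pi(\gamma)\widetilde f(\eta)
 \qquad(\gamma\in\Gamma_z)
\end{equation}
almost everywhere. Suppose that $z\ne z'$, and let $\sigma$ be an initial segment of $z$ but not of $z'$. The abelian factor of $\Gamma_{z'}$ has no element of order $r_\sigma$. Torsion subgroups of $\SL_3(\Z)$ are finite, since this group is virtually torsion-free. Hence $\pi(V_\sigma)$ is finite and $\ker\pi$ is infinite. A Bernoulli shift is mixing, so $\ker\pi$ acts ergodically, and \eqref{eq:untwisted} makes $\widetilde f$ almost everywhere constant. Since $f$ is a reduction, a conull subset of $\{b\}\times Y$ then lies in one $E_x$-class. This is impossible, because the class is countable and $\nu$ is nonatomic.
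\end{proof}

\section{Symbolic and smooth realization}\label{sec:realization}

Both constructions attach periods to the nodes of $\Tr$. Fix an enumeration $s_0,s_1,\ldots$ of $\Tr$ in which each node follows its parent. For a node $s$ of length $n+1$ with last entry $(i,k)\in2\times\N$, we will choose an integer $m_s\geq2$ and put
\begin{equation}\label{eq:periods}
 p_s=2^{m_s}q_n^{\,i},\qquad
 P_s=\prod_{j=1}^{n+1}p_{s\restr j},\qquad P_\varnothing=1.
\end{equation}
The integers $m_s$ are chosen along the enumeration and do not depend on any subtree. For a branch $b=(z,c)$ of $\Tr$, the Chinese remainder theorem gives a unique isomorphism of compact groups
\begin{equation}\label{eq:odometer-limit}
 O_z\cong\varprojlim_n\Z/P_{b\restr n}\Z
\end{equation}
sending $1_z$ to $1$. The $n$th coordinate of the image of $g\in O_z$ is continuous in $(b,g)$. We may therefore take each $m_s$ as large as we wish without changing the odometers.

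The \emph{tower of height $p$} over a Borel system $(Y,f)$ is the system on $Y\times\{0,\ldots,p-1\}$ that raises the second coordinate by one and sends $(\eta,p-1)$ to $(f\eta,0)$.

\subsection{Subshifts}
We use Toeplitz sequences \cite{JK}. Let $(S\xi)(k)=\xi(k+1)$ be the shift on $2^\Z$. Let $D$ be the set of sequences containing at most one symbol $1$. It is closed, and consists of a fixed point and one infinite orbit. For $p\geq3$, define $\sigma_p:2^\Z\to2^\Z$ by
\[
 \sigma_p(\eta)(pk)=1-\eta(k),\qquad
 \sigma_p(\eta)(j)=0\quad\text{if }p\nmid j.
\]
For an invariant set $Y$, put $R_pY=\bigcup_{i<p}S^i\sigma_p(Y)$. This set is invariant, since $\sigma_pS=S^p\sigma_p$. For a finite sequence $\bar p=(p_0,\ldots,p_{n-1})$ and an infinite sequence $\mathbf p$ of integers at least $3$, put
\[
 R_{\bar p}=R_{p_0}\circ\cdots\circ R_{p_{n-1}},\qquad
 X_{\mathbf p}=\bigcap_nR_{\mathbf p\restr n}2^\Z.
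\]
By compactness, $X_{\mathbf p}=R_{p_0}X_{(p_1,p_2,\ldots)}$. For a nonempty tree $U$ on $\{3,4,\ldots\}$, define
\begin{equation}\label{eq:subshift}
 X(U)=\bigcup_{\bar p\in U}R_{\bar p}D\ \cup\bigcup_{\mathbf p\in[U]}X_{\mathbf p}.
\end{equation}

\begin{lemma}\label{lem:toeplitz}
The sets in \eqref{eq:subshift} have the following properties.
\begin{enumerate}
\item They are pairwise disjoint. Each $R_{\bar p}D$ consists of one periodic orbit of length $\prod_jp_j$ and one infinite orbit.
\item Each $X_{\mathbf p}$ consists of a Borel copy of the odometer $\varprojlim_n\Z/p_0\cdots p_{n-1}\Z$ and one further infinite orbit.
\item $X(U)$ is the closure of $\bigcup_{\bar p\in U}R_{\bar p}D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\eta$ contains the word $00$, and let $\xi=S^i\sigma_p(\eta)$ with $0\leq i<p$. Then $\xi\notin D$, and $p$ is the least distance between two symbols $1$ in $\xi$. Their positions determine $i$, and then $\xi$ determines $\eta$. Every sequence in $D$ or in some $R_p2^\Z$ contains $00$, so this decoding can be iterated. On $R_{\bar p}D$ it produces $\bar p$ and stops in $D$. On $X_{\mathbf p}$ it produces $\mathbf p$ and never stops. This proves disjointness, and shows that $R_{\bar p}D$ is the tower of height $\prod_jp_j$ over $D$. Thus (1) holds.

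For (2), put $P_n=p_0\cdots p_{n-1}$. For a nonzero element $g$ of the odometer, or of one of its quotients $\Z/P_n\Z$, let $v(g)$ be the largest $j$ such that $g\equiv0\pmod{P_j}$. Induction on $n$ shows that $\xi\in R_{\mathbf p\restr n}2^\Z$ exactly when, for some $g\in\Z/P_n\Z$,
\begin{equation}\label{eq:toeplitz}
 \xi(k)\equiv v(g+k)\pmod2\qquad\text{whenever }g+k\ne0.
\end{equation}
Indeed, if $\eta$ has phase $g'$, then $S^i\sigma_{p_0}(\eta)$ has phase $i+p_0g'$. By compactness, $\xi\in X_{\mathbf p}$ exactly when \eqref{eq:toeplitz} holds for some $g$ in the odometer. The successive offsets $i$ in the decoding determine $g$. If $g$ is not an integer, \eqref{eq:toeplitz} determines $\xi$. If $g$ is an integer, only $\xi(-g)$ is free. Choosing this symbol to be $0$ gives an equivariant Borel injection of the odometer. Choosing it to be $1$ gives the remaining orbit.

For (3), let $U_p=\{\bar p:(p)^\frown\bar p\in U\}$, so that $X(U)=D\cup\bigcup_{(p)\in U}R_pX(U_p)$. If $\xi_j\in R_{p_j}2^\Z$ and $p_j\to\infty$, every limit point of $(\xi_j)$ lies in $D$. Consequently,
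\[
 \overline{X(U)}\subseteq D\cup\bigcup_{(p)\in U}R_p\overline{X(U_p)}.
\]
Apply this inclusion repeatedly to a point of $\overline{X(U)}$. If the process stops, the point lies in some $R_{\bar p}D$ with $\bar p\in U$. Otherwise it lies in some $X_{\mathbf p}$ with $\mathbf p\in[U]$. Hence $X(U)$ is closed. Finally, each $\xi\in X_{\mathbf p}$ is a shift of $\sigma_{p_0}\cdots\sigma_{p_{n-1}}(\eta)$ for some $\eta$. A window of length at most $P_n$ depends on at most one symbol of $\eta$. Replacing $\eta$ by an element of $D$ with the same symbol there proves density.
\end{proof}

The periodic orbits of $X(U)$ record the products of the nodes of $U$. We remove this information by giving each omitted node a substitute of the same period.

\begin{proposition}\label{prop:subshifts}
There are a Borel map $T\mapsto X_T\in\Sub$ and a Borel system $J_0$ such that $X_T$ is Borel conjugate to $J_0\sqcup O(T)$ whenever $[T]$ is uncountable. Every ergodic invariant probability measure of $J_0$ is carried by a periodic orbit.
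\end{proposition}
\begin{proof}
Choose the integers $m_s$ so that the numbers $P_s$ are pairwise distinct. For a subtree $T$, put
\begin{equation}\label{eq:substitutes}
 U_T=\{(p_{s\restr1},\ldots,p_s):s\in T\}\cup\{(P_s):s\in\Tr\setminus T\},
 \qquad X_T=X(U_T).
\end{equation}
For each $s\in\Tr$, exactly one node of $U_T$ has product $P_s$. The first part of \eqref{eq:substitutes} is a copy of the tree $T$. A node $(P_s)$ in the second part has no extension, since $P_s=p_r$ with $r$ of length one forces $r=s$. Thus the branches of $U_T$ correspond to those of $T$.

By \eqref{eq:odometer-limit} and \eqref{eq:toeplitz}, the maps in Lemma~\ref{lem:toeplitz}(2) are jointly Borel in the branch and the point. They give a Borel embedding of $O(T)$ into $X_T$. The complement of its image has one periodic orbit of length $P_s$ and one infinite orbit for each $s\in\Tr$. The rest of the complement is a Borel copy of $[T]\times\Z$, with translation in the second coordinate. If $[T]$ is uncountable, it is Borel isomorphic to $\C$. The conjugacy type $J_0$ of the complement is then independent of $T$. Its nonperiodic part is a copy of $\C\times\Z$ and has no invariant probability measure.

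By Lemma~\ref{lem:toeplitz}(3), the set $X_T$ meets an open set $V$ exactly when $R_{\bar p}D$ meets $V$ for some $\bar p\in U_T$. This is an open condition on $T$. Such conditions generate the Borel structure of $\Sub$, so $T\mapsto X_T$ is Borel.
\end{proof}

\subsection{Diffeomorphisms}
We obtain odometers from nested periodic balls, a familiar construction in surface dynamics; compare \cite{BF}. The transition regions contain invariant circles. As in \eqref{eq:substitutes}, circles belonging to an omitted node will be produced elsewhere.

Let $d=\dim M\geq2$. We work in a chart in which the given volume is Lebesgue measure. In a closed Euclidean ball $B$, use cylindrical coordinates $(\rho,\theta,\zeta)$ about its center, where $\theta\in\R/\Z$ and $\zeta\in\R^{d-2}$. A \emph{cutoff in $B$} is a smooth function $\chi:B\to[0,1]$ that is independent of $\theta$, has compact support in $\operatorname{int}B\setminus\{\rho=0\}$, and equals $1$ on a nonempty open set. Its \emph{core} is the interior of $\{\chi=1\}$. Every ball has infinitely many cutoffs with pairwise disjoint supports. For $a\in\R$, the \emph{twist}
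\begin{equation}\label{eq:twist}
 \tau(\chi,a):(\rho,\theta,\zeta)\longmapsto(\rho,\theta+a\chi(\rho,\zeta),\zeta),
\end{equation}
extended by the identity, is a volume-preserving diffeomorphism of $M$. It tends to the identity in $\Diff(M)$ as $a\to0$. Its \emph{irrational circles} are the circles with $(\rho,\zeta)$ fixed and $a\chi(\rho,\zeta)$ irrational. For rational $a$, they miss the core.

\begin{proposition}\label{prop:diffeos}
There are a continuous map $T\mapsto f_T\in\Diff(M)$ and a Borel system $J_1$ such that every $f_T$ preserves volume and is Borel conjugate to $J_1\sqcup O(T)$. Every ergodic invariant probability measure of $J_1$ is carried by a periodic orbit or by a finite tower over an irrational circle rotation.
\end{proposition}
\begin{proof}
\emph{Construction.} Choose disjoint balls $B_\varnothing$ and $B^*$, and cutoffs $\chi^*_s$, $s\in\Tr$, in $B^*$ with pairwise disjoint supports. Put $h^*_\varnothing=\tau(\chi^*_\varnothing,1)$, and choose a ball $B'_\varnothing$ in the core of $\chi^*_\varnothing$. Whenever balls $B_r$ and $B'_r$ have been chosen, fix cutoffs $\chi_s$ in $B_r$, one for each child $s$ of $r$, with pairwise disjoint supports. Let $\chi'_s$ be the copy of $\chi_s$ in $B'_r$ under translation and dilation.

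Treat the nonempty nodes in the order of the enumeration. At $s=s_j$, the three cutoffs indexed by $s$ are already fixed. Put
\[
 h_s=\tau(\chi_s,1/p_s),\qquad
 h'_s=\tau(\chi'_s,1/p_s),\qquad
 h^*_s=\tau(\chi^*_s,1/P_s).
\]
For a subtree $T$, define
\[
 k^T_\varnothing=h^*_\varnothing,\qquad
 k^T_s=\begin{cases}h^*_s\circ h_s,&s\in T,\\ h^*_s\circ h'_s,&s\notin T.\end{cases}
\]
Fix a complete compatible metric on $\Diff(M)$. There are finitely many possibilities for $k^T_{s_0}\circ\cdots\circ k^T_{s_{j-1}}$. Choose $m_s$ so large that composing any of them on the right with either possible value of $k^T_s$ moves it by less than $2^{-j}$.

Put $F_s=h_{s\restr1}\circ\cdots\circ h_s$ and $F_\varnothing=\mathrm{id}$. Choose a ball $B_s$ in the core of $\chi_s$ so small that its first $p_s$ iterates under $h_s$ are pairwise disjoint and its first $P_s$ iterates under $F_s$ have diameter at most $2^{-|s|}$. Choose a ball $B'_s$ in the core of $\chi^*_s$ whose first $P_s$ iterates under $h^*_s$ are pairwise disjoint. Here iterates are counted from zero. This completes the recursion. The limit
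\begin{equation}\label{eq:diffeo}
 f_T=\lim_{j\to\infty}k^T_{s_0}\circ\cdots\circ k^T_{s_j}
\end{equation}
exists uniformly in $T$. It preserves volume and depends continuously on $T$.

\emph{Return maps.} Fix $T$ and write $f=f_T$. For $r\in T$, let $f_r$ be the limit of the ordered products of the twists $h_s$ with $r\subsetneq s\in T$. On $B_\varnothing$ we have $f_\varnothing=f$. If $s\in T$ is a child of $r$, disjointness of the supports gives
\begin{equation}\label{eq:return}
 f_r=h_s\circ f_s\quad\text{on }\supp\chi_s.
\end{equation}
Applied first to partial products, this identity shows inductively that each limit $f_s$ exists and is a bijection equal to the identity outside $B_s$. The map $f_r$ fixes every point outside the sets $\supp\chi_s$ for its children $s\in T$.

We claim that, for $s\in T$, the sets $F_s^k(B_s)$, $0\leq k<P_s$, are pairwise disjoint, that $F_s^{P_s}$ is the identity on $B_s$, and that $f=F_s\circ f_s$ on their union. This is clear for the root. Assume it for the parent $r$ of $s$. Since $h_s$ is supported in $B_r$, the map $F_s=F_r\circ h_s$ first returns to $B_r$ after $P_r$ steps, with return map $h_s$. The first two assertions follow from the choice of $B_s$. The third follows from \eqref{eq:return} on the iterates contained in $B_r$. On the other iterates, $f_r$, $h_s$, and $f_s$ are all the identity. This proves the claim.

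Thus $f^k(B_s)=F_s^k(B_s)$, and these sets form the tower of height $P_s$ over $(B_s,f_s)$. In the same way, for every $r\in\Tr$, the iterates of $B'_r$ form a tower of height $P_r$. Its return map is the product of the disjointly supported twists $h'_s$, where $s$ ranges over the children of $r$ outside $T$.

\emph{The orbits.} Following these return maps down the tree shows that every point of $M$ lies in exactly one of the following invariant Borel sets.
\begin{enumerate}
\item[(a)] The periodic points.
\item[(b)] The union of the irrational circles of the twists $h^*_s$, $s\in\Tr$.
\item[(c)] The union, over all nonempty $s\in\Tr$ with parent $r$, of the tower of height $P_r$ over the irrational circles of $h_s$ if $s\in T$, and of $h'_s$ if $s\notin T$.
\item[(d)] The points whose orbit meets every $B_{b\restr n}$, for some $b\in[T]$.
\end{enumerate}
The system (b) does not depend on $T$. The conjugacy type of (c) does not depend on $T$, since $h_s$ and $h'_s$ are conjugate. For $n\geq2$, a circle on which $\chi^*_\varnothing=1/n$ consists of points of exact period $n$, and every point outside $B_\varnothing\cup B^*$ is fixed. Hence, for each $n\geq1$, the points of exact period $n$ form an uncountable Borel set. Selecting the least point of each orbit in a Borel linear order identifies this set with $\C\times\Z/n\Z$. The union of (a), (b), and (c) therefore has a conjugacy type $J_1$ independent of $T$. On each tower in (b) or (c), the coordinates $(\rho,\zeta)$ of the base circle are invariant. This gives the assertion about ergodic measures.

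Finally, let $(b,g)\in O(T)$, and let $g_n\in\Z/P_{b\restr n}\Z$ be its coordinates under \eqref{eq:odometer-limit}. The compact sets $f^{g_n}(B_{b\restr n})$ decrease, and their diameters tend to zero. Sending $(b,g)$ to their common point defines a continuous equivariant map onto (d). It is injective, because the levels of each tower are disjoint and so are the towers over distinct children of a node. Thus (d) is Borel conjugate to $O(T)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fixed-data}]
Take the trees $T_x$ from Corollary~\ref{cor:trees}. Let $\mathbf X_x$ be $X_{T_x}$ or $f_{T_x}$, as appropriate. By Propositions~\ref{prop:subshifts} and~\ref{prop:diffeos}, this assignment is Borel, and $\mathbf X_x$ is Borel conjugate to $J\sqcup O(T_x)$, where $J$ is $J_0$ or $J_1$.

Both choices of $J$ are inert. A measure on a periodic orbit is atomic. The tower of height $P$ over rotation by an irrational number $a$ has the eigenvalue $\exp(2\pi ia/P)$, which is not a root of unity. Theorem~\ref{thm:odometers} now gives Theorem~\ref{thm:fixed-data}(1).

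By Corollary~\ref{cor:trees}(1), the ergodic measures of $\mathbf X_x$ are those of $J$ together with continuum many copies of $(O_z,\mu_z)$ for each $z\in Z$. This list does not depend on $x$. Each system in it has discrete spectrum, so the topological entropy is zero by the variational principle. This proves Theorem~\ref{thm:fixed-data}.

In particular, every $\PCA$ quasi-order reduces to Borel embeddability. Suppose that $\preceq$ is an equivalence relation. Equivalent inputs give systems that embed into each other and are therefore Borel conjugate. Inequivalent inputs give systems that are not almost Borel conjugate. Together with Proposition~\ref{prop:upper}, this proves Theorem~\ref{thm:main}.
\end{proof}

\section{Limitations}\label{sec:limitations}

Our systems have continuum many minimal subsets, and the encoding lies in the way these subsets are assembled. We prove nothing about minimal or uniquely ergodic systems. The smooth construction uses compactly supported twists and does not extend as written to real-analytic diffeomorphisms.

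Theorem~\ref{thm:cber} uses actions of groups containing $\SL_3(\Z)$, so it does not determine the complexity of reducibility among treeable equivalence relations. Odometers cannot replace these actions. Their orbit relations are hyperfinite, and all nonsmooth hyperfinite relations are Borel bireducible \cite{DJK}.

\section*{Declaration on the use of generative AI}

This article was written by an AI system, and its proofs have not been independently refereed. The references were not all checked against the original publications.

\end{document}
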